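# A complexity dichotomy for real and conjugation-closed Holant problems on every finite domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a finite set of functions with algebraic values on an arbitrary finite domain, closed under complex conjugation. We prove that $\mathrm{Holant}(\mathcal F)$, the problem of contracting tensor networks built from $\mathcal F$, is either solvable in polynomial time or #P-hard. We assume no symmetry and no auxiliary functions. The tractable sets are those whose gadgets are direct sums of triangle states under every division of their legs into three groups. This criterion is decidable. The theorem covers all real-valued Holant problems, and it implies a decidable dichotomy for complex-weighted counting CSP.

## 1. Introduction

Fix $q\ge1$ and a finite set $\mathcal F$ of functions $f:[q]^{r}\to\overline{\mathbb Q}$, where $r$ depends on $f$. An instance of $\mathrm{Holant}(\mathcal F)$, or *network*, is a multigraph in which each vertex $v$ carries some $f_v\in\mathcal F$ and an ordering of its incident edge ends. Loops are allowed. The task is to compute
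$$\sum_{\sigma:E\to[q]}\ \prod_v f_v(\sigma|_v).$$
We call $\mathcal F$ *conjugation-closed* if $f\in\mathcal F$ implies $\bar f\in\mathcal F$. Every real-valued set is conjugation-closed. The condition extends the notion of a Hermitian matrix, whose conjugate is the same function with its arguments exchanged.

### Previous results

Partition functions of spin models were classified for increasingly general symmetric matrices [DG, BG, GGJT, CCL], and for Hermitian matrices by Thurley [T]. Bulatov [B] and Dyer and Richerby [DR] classified counting CSP. Cai and Chen [CC] extended this to complex weights, and Liu and Meng [LM] recently proved their criterion decidable. In all these problems a variable can be copied freely. Holant problems, such as counting perfect matchings, drop this assumption.

For $q=2$, dichotomies are known for real sets (Shao and Cai [SC]), conjugation-closed sets (Guan, Shao and Tang [GST]) and all complex sets (Liu, Meng and Wang [LMW]).

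For $q\ge3$, the known dichotomies cover:

- one ternary function invariant under permutations of the domain [CGW];
- symmetric functions for $q=3$, with all unary functions freely available [CLX, CI1, CI2];
- one real symmetric ternary function for $q=4$, again with free unary functions [LFC, D4].

To our knowledge, no classification of all real sets, or even of all $\{0,1\}$-valued sets, was known for any $q\ge3$.

### The new result

A *gadget* is a network with dangling edges, called *legs*. It defines a tensor $\psi$. A *split* divides the legs into three possibly empty groups, so that $\psi\in A\otimes B\otimes C$. For a set $S$ of legs, the *reduced operator* $\rho_S$ is obtained from $\psi\psi^*$ by tracing out the other legs. Its image is the *support* of $\psi$ on $S$. Operators are extended by the identity when necessary.

Following Zou et al. [Z], call $\psi$ a *sum of triangles* if its supports on $A,B,C$ have orthogonal decompositions
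$$\bigoplus_x A_x^B\otimes A_x^C,\qquad \bigoplus_x B_x^A\otimes B_x^C,\qquad \bigoplus_x C_x^A\otimes C_x^B$$
in which
$$\psi=\sum_x\varphi_x^{AB}\otimes\varphi_x^{AC}\otimes\varphi_x^{BC},\qquad \varphi_x^{AB}\in A_x^B\otimes B_x^A,\ \text{ and so on.}$$
Each $\varphi$ is then an invertible matrix. The zero tensor is the empty sum.

On the domain $[q]^8\times[q]^8$, let $\hat f=f^{\otimes8}\otimes\bar f^{\otimes8}$, regarded as a function of the same arity as $f$. For $\sigma\in S_8$, define the unary function $v_\sigma(a,b)=\prod_i[b_i=a_{\sigma(i)}]$.

**Theorem 1.** *Let $\mathcal F$ be a finite conjugation-closed set of functions on $[q]$ with algebraic values. The following are equivalent.*

*(a) Every gadget is a sum of triangles under every split.*

*(b) For every gadget and every split,*
$$\Theta(\psi):=\rho_B\,\rho_{AB}\,\rho_{AC}\,\rho_C\quad\text{is Hermitian.}\tag{$\star$}$$

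*(c) Some real orthogonal matrix of order $q^{16}$, acting on every leg, fixes $\hat f$ for all $f\in\mathcal F$ and sends*
$$v_{(2367)}\mapsto v_{(2376)},\qquad v_{(1256)}\mapsto v_{(1265)},\qquad v_{(3478)}\mapsto v_{(3487)}.$$

*If these conditions hold, $\mathrm{Holant}(\mathcal F)$ is solvable in deterministic polynomial time. Otherwise it is #P-hard under polynomial-time Turing reductions. Given $q$ and $\mathcal F$, one can decide which case holds.*

The theorem also classifies $\#\mathrm{CSP}(\mathcal G)$ for every finite set $\mathcal G$ with complex algebraic values, because this problem is equivalent to $\mathrm{Holant}(\mathcal G\cup\bar{\mathcal G}\cup\{=_3\})$. Indeed, replace each conjugated constraint $\bar g$ by $t$ copies of $g$. The value becomes $\sum_{w\neq0}c_ww^t$, with polynomially many known $w$. Interpolation recovers the $c_w$, and hence the original value $\sum c_w\bar w$.

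For $q=2$ the earlier criteria are more explicit than ours. General complex Holant problems without conjugation closure are not covered here.

### Method and credits

We close $\mathcal F$ under operations that preserve its complexity, and identify two obstructions that imply hardness. Without them, every edge space decomposes, or carries only matrices along paths, or acquires a copyable basis after doubling. This gives an algorithm by induction on dimension.

Several ingredients have earlier sources:

- Frames come from [BD, DR], and summation by row classes from [CC].
- Testing a criterion on a power of the language follows [DR, LM].
- Section 5 uses the Petz recovery map [P], fixed algebras of channels [AGG], and decompositions in the spirit of [BV].
- One hardness step is the algebraic central limit theorem [GW].
- Entanglement methods for Boolean Holant problems appear in [CFS, GST].

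Besides standard linear algebra and Tarski's decision procedure, we use four published results.

1. Let $K$ be a symmetric nonnegative algebraic matrix with $0<K(x,y)^2<K(x,x)K(y,y)$ for some $x,y$. Then computing $\sum_\sigma\prod_{uv\in E}K(\sigma(u),\sigma(v))$, summed over the vertex assignments of an input multigraph, is #P-hard [BG].
2. Counting independent sets is #P-hard [PB].
3. Let a set of relations on a finite domain contain equality and be closed under conjunction and existential quantification. Then it contains every nonempty relation preserved by all its polymorphisms [G].
4. Two finite lists of real tensors on the same domain, with matching arities, give equal values on all closed networks if and only if a real orthogonal matrix maps one list to the other [Y].

## 2. Conventions and the identity $(\star)$

We work with directed networks having several kinds of edges. A *sort* is a name $A$ together with a space $\mathbb C^d$, $d\ge1$, with its standard basis and inner product. Each leg has type $A$ or $A^*$, and an edge joins $A$ to $A^*$. A *space* is a tensor product of legs. We give $\mathrm{End}(H)=H\otimes H^*$ the Hilbert–Schmidt inner product.

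Conjugating a tensor conjugates its entries and dualizes its legs. A *language* is a finite conjugation-closed set of tensors with algebraic entries, over finitely many sorts. Gadgets may be disconnected and may contain edges without vertices. Thus identities, compositions, adjoints, partial traces and the multiplication map of $\mathrm{End}(H)$ are all given by gadgets. A tensor has *full rank* on a space if its support is that whole space.

To convert $\mathcal F$ into a language $\mathcal L_0$, put $V=\mathbb C^q$. Take each $f$ as an element of $V^{\otimes r}$, add $\sum_ae_a\otimes e_a$, and add all conjugates. Since $\mathcal F$ is conjugation-closed, forgetting directions identifies the gadgets of $\mathcal L_0$ with those of $\mathcal F$.

Every reduction below works in a fixed number field closed under conjugation.

**Lemma 2.**

1. *Property $(\star)$ is unchanged by nonzero scalars and by isometric embeddings of $A,B,C$.*
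2. *If tensors $\psi_x$ have pairwise orthogonal supports on each of $A,B,C$, then $\sum_x\psi_x$ satisfies $(\star)$ if and only if each $\psi_x$ does.*
3. *If $\psi'\ne0$ and $\psi\otimes\psi'$ satisfies $(\star)$, then so does $\psi$.*
4. *Every sum of triangles satisfies $(\star)$.*

*Proof.* The operator $\Theta$ respects isometries, such direct sums, and tensor products. This proves 1 and 2.

For 3, note that $\operatorname{tr}\Theta=\operatorname{tr}(YZ)$ with $Y=\operatorname{tr}_B(\rho_B\rho_{AB})$ and $Z=\operatorname{tr}_C(\rho_{AC}\rho_C)$. For a nonzero tensor, both $Y$ and $Z$ dominate a positive multiple of $\rho_A$. Hence $\operatorname{tr}\Theta(\psi')>0$. Now take the partial trace of $\Theta(\psi)\otimes\Theta(\psi')$.

For 4, it suffices to treat a tensor $\varphi$ on two of the parts. On $A\otimes B$ we get $\Theta=\|\varphi\|^2(\rho_B\varphi)(\rho_A\varphi)^*$, and $\rho_A\varphi=\rho_B\varphi$. The case $A\otimes C$ is the same. On $B\otimes C$ we get $\Theta=\rho_B^2\otimes\rho_C^2$. ∎

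## 3. Closing a language

A sort $X$ is *classical* if $\sum_xe_x^{\otimes2}$ and $\sum_xe_x^{\otimes3}$ are present. Gadgets then give equalities of all arities and directions on $X$. We also write $X$ for the index set of its basis.

Each operation below adds a tensor with algebraic entries, and its conjugate, to a language $\mathcal L$.

- **O1.** Add a scalar multiple of a gadget.
- **O2.** For a nonzero positive semidefinite operator $M\in\mathcal L$, add the projection onto its top eigenspace, or add $M^t$ with $t\in\mathbb Q$. Here $0^t=0$.
- **O3.** For a nonzero orthogonal projection $P\in\mathcal L$ on $H$, add a fresh sort $S$ and an isometry $\iota:S\to H$ with $\iota\iota^*=P$.
- **O4.** Suppose $u:\mathbb C^b\otimes\mathbb C^c\to H$ is unitary and $\mathcal L$ contains the orthogonal projection of $\mathrm{End}(H)$ onto $u(\mathrm{End}(\mathbb C^b)\otimes1)u^*$. Add fresh sorts $B,C$ and the tensor $u:B\otimes C\to H$.
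- **O5.** Add a basis vector $e_x$ of a classical sort.
- **O6.** If $f\otimes g\in\mathcal L$ and $g\ne0$, add $f$.

**Lemma 3.** *Operations O1–O5 preserve the Holant problem up to polynomial-time Turing equivalence. Operations O1–O6 preserve the property that all gadgets satisfy $(\star)$ under all splits.*

*Proof.* O1 is immediate.

*O2.* Put $M^s$ in all $n$ positions of the new tensor. For real $s$, each entry of the gadget has the form $\sum_wc_ww^s$. Here $w$ ranges over the polynomially many distinct products of $n$ positive eigenvalues of $M$. The values at $s=1,2,\ldots$ determine the $c_w$ by Vandermonde interpolation. This gives the value for $M^t$. The coefficient of the largest $w$ is the value for the top projection.

The entries of $\Theta-\Theta^*$ are also exponential sums with positive bases. They vanish at all positive integers, hence at all real $s$. The top projection is the limit of $(M/\|M\|)^s$.

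*O3 and O4.* We claim that a new gadget without legs of fresh sorts is an explicit scalar multiple of an old gadget of linear size.

For O3, every $S$-edge joins $\iota$ to $\iota^*$, which gives $P$. For O4, the $C$-edges pair the copies of $u$ with the copies of $u^*$. Each pair is the map $a\mapsto\operatorname{tr}_C(u^*au)$. The $B$-edges arrange these pairs in cycles. Up to a power of $c$, a cycle is the form $\operatorname{tr}(E(a_1)\cdots E(a_\ell))$, where $E$ is the given projection. Loops without vertices contribute dimensions. This proves the claim and the reductions.

Now let $\psi$ have fresh legs. For O3, apply $\iota$ or its conjugate to each of them and use Lemma 2(1). For O4, form $\psi\otimes\bar\psi$, keeping each leg in the same part as its conjugate. Embed each resulting $\mathrm{End}(B)$ in $\mathrm{End}(H)$ by $a\mapsto u(a\otimes1)u^*$, and similarly for $C$. These maps are gadgets and multiples of isometries. The claim and Lemma 2(1,3) give $(\star)$ for $\psi$.

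*O5.* Let $\psi(y)$ be the new gadget with $e_y$ in place of $e_x$. Joining all these positions by an equality shows that $\sum_y\psi(y)\otimes e_y^{\otimes j}$ is an old gadget for every $j$. Take $j=3$ and give one new leg to each part. Lemma 2(2) gives $(\star)$ for $\psi(x)$.

For the reduction, the old gadgets with a single leg $X$ span a unital algebra of functions on $X$. Such an algebra consists of all functions constant on the blocks of some partition. So the indicator $\chi$ of the block of $x$ is a fixed linear combination of gadgets. For a closed network, $y\mapsto\psi(y)$ is constant on that block. Therefore $\psi(x)=\sum_y\chi(y)\psi(y)/\sum_y\chi(y)$, which takes a constant number of oracle calls.

*O6.* A new gadget tensored with copies of $g$ and $\bar g$ is an old gadget. Apply Lemma 2(3). ∎

A *system* $\mathcal W$ is a possibly infinite conjugation-closed family of sorts and tensors that contains an outcome of every admissible application of O1–O5. We obtain the closure of a language by applying all operations in successive stages. Every finite part of the closure is reached by finitely many operations, so Lemma 3 applies to it.

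A subspace is *definable* if its orthogonal projection belongs to $\mathcal W$. All $*$-algebras below contain the identity. Recall that a $*$-algebra $N\subseteq\mathrm{End}(H)$ has the form
$$H=\bigoplus_xP_x\otimes Q_x,\qquad N=\bigoplus_x\mathrm{End}(P_x)\otimes1.\tag{1}$$
If $N$ is definable, the unitary identification can be chosen algebraic.

**Lemma 4.** *Let $\mathcal W$ be a system.*

1. *Definable subspaces are closed under intersections, images under maps in $\mathcal W$, and preimages under injective maps in $\mathcal W$. The center of a definable $*$-algebra is definable.*
2. *Let $Z\subseteq\mathrm{End}(H)$ be a definable commutative $*$-algebra with minimal projections $z_x$. There is a classical sort $X$ with $\sum_xe_x\otimes z_x\in\mathcal W$, and every $z_x$ belongs to $\mathcal W$.*

*Proof.* 1. The projection onto the image of $M$ is $(MM^*)^0$. A nonzero intersection of the images of projections $P,Q$ is the top eigenspace of $PQP$. For a preimage, intersect with the image of $M$ and apply $(M^*M)^{-1}M^*$.

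Let $(n_i)$ be an orthonormal basis of a definable $*$-algebra $N$. The map $b\mapsto\sum_in_ibn_i^*$ is a gadget made from the projection onto $N$. By (1), its image is the commutant of $N$. Intersecting with $N$ gives the center.

2. Let $r_x=\operatorname{rank}z_x$. Apply O3 with $\iota e_x=z_x/\sqrt{r_x}$. The trace of a product of two elements gives binary equality. The trace of three gives ternary equality with weights $r_x^{-1/2}$. Joining two copies of the latter along two legs gives $\operatorname{diag}(1/r_x)$. Then O2 supplies $\operatorname{diag}(\sqrt{r_x})$, which removes all the weights. Finally apply O5. ∎

## 4. Two obstructions

A *classical obstruction* in $\mathcal W$ is a symmetric nonnegative matrix $K\in\mathcal W$, indexed by $X^n$ for a classical sort $X$, such that $0<K(x,y)^2<K(x,x)K(y,y)$ for some $x,y$.

A *spectral obstruction* is a positive semidefinite operator $\Phi\in\mathcal W$ on some $\mathrm{End}(H)$ such that:

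- $\Phi(b^*)=\Phi(b)^*$ for all $b$;
- its largest eigenvalue is $1$ and is simple, with the identity as eigenvector;
- its rank is at least $2$.

For such a $\Phi$, let $\tau$ denote the normalized trace on any tensor power of $H$. Choose an eigenbasis of algebraic Hermitian matrices $a_0=1,a_1,\ldots$ with $\tau(a_ia_j)=\delta_{ij}$ and eigenvalues $\lambda_i$. Let $\lambda\in(0,1)$ be the second largest eigenvalue, with eigenvectors $a_1,\ldots,a_r$. Up to a scalar and the order of its legs, $\Phi^t$ is the following operator on $H\otimes H$:
$$J_t=\sum_i\lambda_i^t\,a_i\otimes a_i=1+\lambda^th+o(\lambda^t),\qquad h=\sum_{\alpha=1}^ra_\alpha\otimes a_\alpha .\tag{2}$$

**Proposition 5.** *If $\mathcal W$ has an obstruction, then some language contained in $\mathcal W$ has a #P-hard Holant problem.*

*Proof.* For a classical obstruction, use the equalities and [BG]. For a spectral obstruction, we count independent sets using an oracle for networks of $\Phi$. Integer parameters below are given in unary.

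**Step 1: moments.** Take any number of copies of $H$, called sites, and let $h_{uv}$ be $h$ acting on distinct sites $u,v$. We compute $\tau(G^m)$ for $G=\sum_jh_{u_jv_j}$.

Let $\Pi_t=\prod_j(J_t)_{u_jv_j}$, in any fixed order. By the binomial theorem, $\tau((\Pi_t-1)^m)$ is a linear combination of $m+1$ network values. It has the form $\sum_wc_ww^t$ for polynomially many products $w$ of eigenvalues. In $\Pi_t-1$, every base is at most $\lambda$, and the base $\lambda$ has coefficient $G$. Hence $c_{\lambda^m}=\tau(G^m)$, and interpolation finds it.

We may also give the terms of $G$ coefficients from any fixed finite set of algebraic numbers. Group the terms by coefficient. The moment is then a polynomial of degree $m$ in a constant number of variables. Repeating terms evaluates it at positive integers, so we can interpolate it.

**Step 2: Gaussian vectors.** Define
$$\phi(\xi)=\tau\Big(\exp\sum_{\alpha=1}^r\xi_\alpha a_\alpha\Big),\qquad \xi\in\mathbb C^r.$$
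Let $\gamma_g$ be independent standard Gaussian vectors in $\mathbb R^r$. Consider a list $\xi_v=\sum_gc_{vg}\gamma_g$ with coefficients from a fixed finite set of algebraic numbers. We compute the coefficients of the formal series
$$\mathbb E\prod_v\phi(s\xi_v).\tag{3}$$

Use a site for each $v$ and $N$ sites $(g,i)$ for each $g$. Put
$$G_N=\sum_{v,g,i}c_{vg}h_{v,(g,i)}=\sum_{g,\alpha}O_{g\alpha}S_{g\alpha},\qquad O_{g\alpha}=\sum_vc_{vg}a_\alpha^{(v)},\quad S_{g\alpha}=\sum_{i=1}^Na_\alpha^{(g,i)}.$$
Expand the normalized trace of a product of $2m$ operators $S_{g\alpha}$. A site used exactly once contributes zero. So this trace is a polynomial in $N$ of degree at most $m$. Its coefficient of $N^m$ comes from terms in which each site that occurs is used exactly twice. It therefore counts the pairings that match equal indices $(g,\alpha)$. By Wick's formula, this is the corresponding moment of the $\gamma_{g\alpha}$.

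The coefficient of $N^m$ in $\tau(G_N^{2m})$ is consequently
$$\mathbb E\,\tau\Big(\big(\textstyle\sum_{g,\alpha}\gamma_{g\alpha}O_{g\alpha}\big)^{2m}\Big).$$
This is $(2m)!$ times the coefficient of $s^{2m}$ in (3). Step 1 and interpolation in $N$ compute it. The odd coefficients vanish.

**Step 3: a nonzero cumulant.** Write $\log\phi=\sum_{j\ge2}p_j$, with $p_j$ real and homogeneous of degree $j$. Here $p_2=\frac12\sum\xi_\alpha^2$. Since $\phi$ grows at most exponentially, it is not $\exp(p_2)$. Fix $k\ge3$ with $p_k\ne0$.

Replace each $\xi_v$ in the list by $N$ copies of each $\omega\xi_v$ with $\omega^k=1$. The product in (3) becomes
$$\exp\Big(Nk\sum_v\sum_{j\ge1}s^{jk}p_{jk}(\xi_v)\Big).$$
Its coefficient of $s^{kn}$ is a polynomial in $N$ of degree at most $n$. The coefficient of $N^n$ is $\frac{k^n}{n!}(\sum_vp_k(\xi_v))^n$. So we can compute $\mathbb E(\sum_vp_k(\xi_v))^n$.

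Let $p$ be the symmetric multilinear form of $p_k$. We have
$$2^kk!\,p(\eta_1,\ldots,\eta_k)=\sum_{\epsilon\in\{\pm1\}^k}\epsilon_1\cdots\epsilon_k\ p_k\Big(\sum_i\epsilon_i\eta_i\Big),$$
and $-p_k(\xi)=p_k(\zeta\xi)$ when $\zeta^k=-1$. Thus we can compute
$$\mathbb E\Big(\sum_jp(\eta_{j1},\ldots,\eta_{jk})\Big)^n\tag{4}$$
whenever each $\eta$ is $z$ or $\bar z$, with $z$ taken from a family of independent standard complex Gaussian vectors.

**Step 4: edge colorings.** Let $\Gamma$ be a connected, loopless, $k$-regular multigraph with $n$ vertices. Let $p(\Gamma)$ be the value of the network with $p$ at every vertex. Suppose each vertex has a list of allowed colorings of its incident edges, using four colors.

Take an independent complex Gaussian vector $z_{e,c}$ for each edge $e$ and color $c$. One end of $e$ uses $z_{e,c}$ and the other uses $\bar z_{e,c}$. In (4), include one term for each vertex and each coloring allowed there.

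Consider a product in the expansion that contains $n_v$ terms from vertex $v$. For $e=uv$, multiplying all $z_{e,c}$ by a common phase shows that its expectation vanishes unless $n_u=n_v$. Connectivity then forces $n_v=1$ for all $v$. The two ends of each edge must also choose the same color. Hence (4) equals
$$n!\ p(\Gamma)\cdot\#\{\text{edge colorings allowed at every vertex}\}.$$
Allowing only one color computes $p(\Gamma)$. So we can count these colorings whenever $p(\Gamma)\ne0$.

**Step 5: a suitable graph.** Take $w\ge3$ parallel tracks. A *brick* on two adjacent tracks consists of two vertices joined by $k-2$ edges. The first vertex receives both tracks and the second emits them. A *round* places bricks on tracks $(1,2),(3,4),\ldots$ and then on $(2,3),(4,5),\ldots$. Let $\Gamma$ consist of $T$ rounds, with the tracks closed cyclically. It is connected.

A brick has matrix $Q^{\mathsf T}Q$, where $Q$ is $p$ viewed as a map from two legs to $k-2$ legs. The two layers of a round thus have matrices $Q_1^{\mathsf T}Q_1$ and $Q_2^{\mathsf T}Q_2$, where $Q_1,Q_2$ are tensor products of copies of $Q$ and identities. It follows that $p(\Gamma)$ is the sum of the $2T$-th powers of the singular values of $Q_1Q_2^{\mathsf T}$.

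The network $Q_1Q_2^{\mathsf T}$ is a path of $w-1$ copies of $p$. Let $y$ maximize $|p_k|$ on the real unit sphere. Then $p(y,\ldots,y,\cdot)=\kappa y$ with $\kappa\ne0$. Putting $y$ on every leg of the path gives $\kappa^{w-1}\neq 0$. Hence $p(\Gamma)>0$.

Color each track edge by a bit, and require the internal edges of a brick to display its two incoming bits. A brick can then pass its bits unchanged, swap them, or pass them while forbidding $11$. Given a graph on $w$ vertices, treat its edges in turn: bring the two relevant bits together by swaps, forbid $11$, and undo the swaps. This takes polynomially many rounds. The allowed colorings correspond bijectively to the independent sets. ∎

**Lemma 6.** *If $\mathcal W$ has an obstruction, then some tensor in $\mathcal W$ violates $(\star)$.*

*Proof.* For a classical obstruction at $x,y$, take
$$\psi=\sum_{a,b}K(a,b)\,e_a\otimes e_b\otimes(e_a\otimes e_b).$$
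The operators $\rho_B,\rho_{AB},\rho_C$ are diagonal. Put $c=\rho_B(y,y)K(x,x)K(x,y)>0$. The entry of the real matrix $\Theta$ in row $(x,y,(x,x))$ and column $(y,y,(y,x))$ is $cK(x,y)^4$. The transposed entry is $cK(x,x)^2K(y,y)^2$. These differ.

For a spectral obstruction, take $\psi=J_t$. Let $A,B$ be its two output factors and $C$ its two input factors. Put $\varepsilon=\lambda^t$ and $D=\dim H$. Up to $o(\varepsilon)$,
$$\rho_B=D\cdot1,\qquad\rho_{AB}=1+2\varepsilon h,\qquad\rho_C=1+2\varepsilon h^{\mathsf T},\qquad\rho_{AC}=P+\varepsilon Y.$$
Here $Y$ is Hermitian, and $P=\omega\omega^*$ for $\omega=\sum_ie_i\otimes e_i$ on $A$ and the first input factor. Thus
$$\Theta-\Theta^*=2D\varepsilon\big([h,P]+[P,h^{\mathsf T}]\big)+o(\varepsilon).$$
The second commutator acts trivially on $B$. So the component of the bracket along $a_1$ on $B$ is $[a_1\otimes1,P]$. This is nonzero because $a_1$ is not scalar. Hence $(\star)$ fails for large $t$. ∎

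## 5. Systems without obstructions

Throughout this section, $\mathcal W$ is a system without obstructions.

**Lemma 7.** *Let $X$ be a classical sort.*

1. *Suppose $\sum_{x\in X^n}e_x\otimes\psi(x)\in\mathcal W$. Let $\rho(x)$ be the reduced operator of $\psi(x)$ on a fixed set of legs. Any two nonzero $\rho(x)$ are proportional or have orthogonal images.*
2. *There is an operation $\mu:X^3\to X$ with $\mu(a,b,b)=\mu(b,b,a)=a$ which, applied coordinatewise, preserves $\{x:g(x)\ne0\}$ for every $g\in\mathcal W$ on any $X^n$.*

*Proof.* 1. The matrix $K(x,y)=\operatorname{tr}(\rho(x)\rho(y))$ is in $\mathcal W$ and is not an obstruction. So each entry is zero or attains equality in the Cauchy–Schwarz inequality.

2. These relations contain equality and are closed under conjunction. Summing $|g|^2$ shows that they are closed under existential quantification. Apply part 1 to $|g|^2$, with its arguments divided into rows and columns. It shows that two rows of such a relation are equal or disjoint.

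Let $u,v\in X^{X^2}$ be the two coordinate projections. Consider the relation generated from $(u,u),(u,v),(v,v)$ by the common polymorphisms. By [G] it is one of our relations. Its rows $u$ and $v$ intersect, so it contains $(v,u)$. A polymorphism producing this element satisfies $\mu(u,u,v)=v$ and $\mu(u,v,v)=u$. ∎

**Lemma 8.** *Let $\Phi\in\mathcal W$ be a unital completely positive map on $\mathrm{End}(H)$ that is positive semidefinite as an operator. Then $\Phi$ is the orthogonal projection onto a $*$-algebra.*

*Proof.* Write $\Phi(b)=\sum_ik_ibk_i^*$. Being unital and self-adjoint, $\Phi$ preserves traces. Therefore
$$\sum_i\|k_ib-bk_i\|^2=2\|b\|^2-2\langle b,\Phi(b)\rangle .$$
So all eigenvalues are at most $1$, and the fixed space $N$ is the commutant of the $k_i$. It is a $*$-algebra, definable by O2. Write it as in (1), with minimal central projections $z_x$.

Each $k_i$ has the form $\bigoplus_x1\otimes k_{i,x}$. Thus $\Phi$ preserves every block $z_x\mathrm{End}(H)z_y$, and on block $(x,x)$ it is $\mathrm{id}\otimes\Phi_x$. By Lemma 4, O3 and O4, we may take $P_x,Q_x$ to be sorts, and then $\Phi_x\in\mathcal W$. The map $\Phi_x$ fixes only scalars. It is not a spectral obstruction, so it has rank one.

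Let $K_t(x,y)$ be the trace of $\Phi^t$ on block $(x,y)$. This matrix is symmetric and nonnegative, and it belongs to $\mathcal W$ by Lemma 4(2). Its diagonal entries are $(\dim P_x)^2$. Its other entries tend to zero as $t\to\infty$. If $\Phi$ were nonzero on an off-diagonal block, $K_t$ would be a classical obstruction for large $t$. Hence $\Phi$ is the projection onto $N$. ∎

For $\psi\in A\otimes B\otimes C$ with full rank on $A$, define
$$\mathcal A_B(\psi)=\{a\in\mathrm{End}(A):a\psi\in\mathrm{End}(B)\psi\}.$$
If $\psi\in\mathcal W$, this space is definable by Lemma 4(1), since $a\mapsto a\psi$ is injective. It commutes with $\mathcal A_C(\psi)$: if $a\psi=b\psi$ and $a'\psi=c\psi$, then $aa'\psi=bc\psi=a'a\psi$.

For a sum of triangles,
$$\mathcal A_B(\psi)=\bigoplus_x\mathrm{End}(A_x^B)\otimes1,\qquad \mathcal A_C(\psi)=\bigoplus_x1\otimes\mathrm{End}(A_x^C).\tag{5}$$
Both inclusions $\supseteq$ follow from the invertibility of the $\varphi$'s. Equality follows because the two right sides are each other's commutants.

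**Proposition 9.** *Every $\psi\in\mathcal W$ is a sum of triangles under every split.*

*Proof.* Assume $\psi\neq0$. By O3 we may assume full rank on $A$, $B$ and $C$.

*First suppose $\rho_A=1$.* Then $\psi$ is an isometry $V:H\to B\otimes C$, where $H=A^*$. Put
$$\Lambda(b)=\operatorname{tr}_C(VbV^*),\qquad\sigma=\Lambda(1),\qquad\theta(b)=\sigma^{-1/2}\Lambda(b)\sigma^{-1/2},\qquad\Phi=\Lambda^*\theta.$$
The maps $\theta$ and $\Lambda^*$ are unital and completely positive. The operator $\Phi\in\mathcal W$ is positive semidefinite and has the same kernel as $\Lambda$. By Lemma 8 it projects onto a $*$-algebra $N$, and so $\Lambda=\Lambda\Phi$.

For a unitary $u\in N$ we have $u=V^*(\theta(u)\otimes1)V$, and $\theta(u)$ is a contraction. Since $u$ preserves norms, $(\theta(u)\otimes1)V$ must map into the image of $V$. It therefore equals $Vu$. Unitaries span $N$, so
$$(\theta(n)\otimes1)V=Vn\qquad(n\in N).$$
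Full rank on $B$ makes $\theta(n)$ the unique solution of this equation. Hence $\theta$ restricts to an injective unital $*$-homomorphism on $N$.

Write $N$ as in (1). Then $B=\bigoplus_xP_x\otimes R_x$ and $V=\bigoplus_x1\otimes V_x$, with $V_x:Q_x\to R_x\otimes C$. The equation $\Lambda=\Lambda\Phi$ gives
$$\operatorname{tr}_C(V_xbV_y^*)=0\quad(x\ne y),\qquad \operatorname{tr}_C(V_xbV_x^*)=\operatorname{tr}(b)\,\sigma_x$$
for positive operators $\sigma_x$. Equivalently,
$$\rho_{AB}=\bigoplus_x\omega_x\omega_x^*\otimes1_{Q_x^*}\otimes\sigma_x,$$
where $\omega_x\in P_x^*\otimes P_x$ is the identity tensor.

Purify the last two factors separately, using orthogonal spaces for different $x$. This gives a sum of triangles with the same $\rho_{AB}$. Two tensors with the same $\rho_{AB}$ differ by a unitary between their supports on $C$. So $\psi$ is a sum of triangles.

*Now let $\rho=\rho_A$ be arbitrary.* By the first case and symmetry, both $\psi'=\rho^{-1/2}\psi$ and $\psi''=\rho_B^{-1/2}\psi$ are sums of triangles. Put $N=\mathcal A_B(\psi')$. Then
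$$\rho^{1/2}N\rho^{-1/2}=\mathcal A_B(\psi)=\mathcal A_B(\psi'').$$
By (5), both this space and $N$ are closed under adjoints. Hence $\rho N\rho^{-1}=N$.

Conjugation by $\rho$ is a positive definite operator on $\mathrm{End}(A)$, so its logarithm $[\log\rho,\cdot]$ also preserves $N$. Every derivation of $N$ is inner. Thus $\log\rho=n+n'$, with $n\in N$ and $n'$ commuting with $N$. By (5), $\rho^{1/2}=e^{n/2}e^{n'/2}$ acts as a tensor product on each summand $A_x^B\otimes A_x^C$ of $\psi'$. So $\psi=\rho^{1/2}\psi'$ is a sum of triangles. ∎

Call a sort $A$ *primitive* if the only definable $*$-algebras in $\mathrm{End}(A)$ are $\mathbb C1$ and $\mathrm{End}(A)$. Call it *discrete* if the Hilbert space $\mathrm{End}(A)$ has an orthogonal basis whose algebra of diagonal operators is definable. One-dimensional sorts are discrete. Both notions are unchanged by dualizing.

**Proposition 10.** *Let $\psi\in\mathcal W$ have full rank on a leg $A$ that is primitive and not discrete. Then $\psi$ has another leg $B$ that is not discrete and satisfies $\dim B\ge\dim A$. If the dimensions are equal, then $\psi=M\otimes\psi'$ for an invertible matrix $M$ on the legs $A,B$.*

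*Proof.* Let $d=\dim A\ge2$. Applying a multiple of $\rho_A^{-1/2}$, we may assume $\rho_A=1/d$.

Let $S$ be a set of other legs. By Proposition 9, (5) and primitivity, there are two possibilities:

- $\mathcal A_S(\psi)=\mathrm{End}(A)$. We then say that $S$ *reads* $A$.
- $\mathcal A_S(\psi)=\mathbb C1$. Then there is a single triangle, with trivial side between $A$ and $S$, so $\rho_{AS}=\rho_A\otimes\rho_S$.

The set of all other legs reads $A$, and the empty set does not. Let $S$ be a minimal set that reads $A$.

The tensor $\rho_{AS}\in\mathrm{End}(A)\otimes\mathrm{End}(S)$ has full rank on $\mathrm{End}(A)$. Indeed, if $\operatorname{tr}_A(a\rho_{AS})=0$, then $a\psi$ is orthogonal to $\mathrm{End}(S)\psi$. It also lies in that space, so $a=0$.

**The set $S$ is a single leg.** Suppose instead that $S$ is the disjoint union of nonempty sets $B$ and $C$. Let $D$ consist of the remaining legs. Regard $T=\rho_{ABC}$ as a tensor in $\mathcal W$ with the three parts $\mathrm{End}(A),\mathrm{End}(B),\mathrm{End}(C)$. Let $e$ be the orthogonal projection of $\mathrm{End}(A)$ onto $\mathbb C1$. Then $eT=\rho_A\otimes\rho_{BC}$. We claim that $e\in\mathcal A_{\mathrm{End}(B)}(T)$.

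Write $\psi$ as a sum of triangles for the split $B,C,E$, where $E=A\otimes D$. Let $\sigma_x$ be the reduced operator of $\varphi_x^{BE}$ on $B_x^E$, normalized to trace one. Define a linear map on $\mathrm{End}(B)$ by
$$\beta(b)=\bigoplus_x\operatorname{tr}_{B_x^E}(b_{xx})\otimes\sigma_x,$$
where $b_{xx}$ is the diagonal block of $b$ on summand $x$. This map fixes $\rho_{BC}$, and
$$\beta T=\bigoplus_x\varphi_x^{BC}(\varphi_x^{BC})^*\otimes\sigma_x\otimes\eta_x$$
for operators $\eta_x$ on $A\otimes C_x^E$. Tracing out $B$ gives $\rho_{AC}$, which equals $\rho_A\otimes\rho_C$ by the minimality of $S$. Hence each $\eta_x$ acts as the identity on $A$. It follows that
$$\beta T=e\beta T=\beta eT=eT,$$
which proves the claim.

The same holds with $C$ in place of $B$. By Proposition 9 and (5), applied to $T$,
$$Z=\mathcal A_{\mathrm{End}(B)}(T)\cap\mathcal A_{\mathrm{End}(C)}(T)$$
is a definable commutative $*$-algebra. It contains the rank-one projection $e$. Its minimal projections therefore decompose $\mathrm{End}(A)=\bigoplus_xU_x$, with $U_0=\mathbb C1$.

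Let $z_x$ be the projection onto $U_x$. By Lemma 4(2), the maps $(a,b)\mapsto z_x(a)z_y(b)^*$ form one tensor in $\mathcal W$ with classical legs $x,y$. By Lemma 7(1), the spaces $\operatorname{span}(U_xU_y^*)$ are pairwise equal or orthogonal.

The space $\operatorname{span}(U_xU_x^*)$ contains an element of nonzero trace. So it equals $U_0U_0^*=\mathbb C1$. For nonzero $a,b\in U_x$, both $aa^*$ and $ba^*$ are thus scalars. Then $a$ is invertible and $b$ is proportional to $a$. Every $U_x$ is therefore a line, and $A$ is discrete. This is a contradiction, so $S=\{B\}$ for a single leg $B$.

**The leg $B$ is not discrete.** The map $L(b)=\operatorname{tr}_B(\rho_{AB}b)$ belongs to $\mathcal W$ and maps $\mathrm{End}(B)$ onto $\mathrm{End}(A)$. Suppose $B$ were discrete, with basis $(b_x)$ and diagonal algebra $Z$. By Lemmas 4(2) and 7(1), the nonzero vectors $Lb_x$ are pairwise proportional or orthogonal. They span $\mathrm{End}(A)$, so they yield an orthogonal basis. Its diagonal algebra is $LZL^*$, which is definable. Then $A$ would be discrete.

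**Dimensions.** Let $U$ be the support of $\psi$ on all legs other than $B$. Since $B$ reads $A$, the space $U$ is invariant under $\mathrm{End}(A)$. Thus $U=A\otimes U'$, and
$$d\cdot\dim U'=\operatorname{rank}\rho_B\le\dim B.$$
If $\dim B=d$, then $U'$ is a line, which gives the factorization. ∎

## 6. The algorithm

In this section, $\mathcal W$ is a system without obstructions that is also closed under O6.

Fix a finite set $\mathcal S$ of sorts, an integer $r$, and a conjugation-closed number field $\mathbb K$. The problem $\mathrm{Eval}(\mathcal S,r,\mathbb K)$ asks for the value of a closed network with edge sorts in $\mathcal S$. Its vertex tensors are part of the input. They have at most $r$ legs, have entries in $\mathbb K$, and are promised to lie in $\mathcal W$. Time is measured in the total bit length.

Each reduction below uses finitely many fixed tensors of $\mathcal W$ and may enlarge $r$ and $\mathbb K$.

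### 6.1 Frames

Fix a classical sort $X$ and an operation $\mu$ as in Lemma 7(2). Call a relation *invariant* if $\mu$ preserves it.

A *fork* of $R\subseteq X^n$ is a triple $(i,a,b)$ for which some $v,v'\in R$ agree before coordinate $i$ and have $v_i=a$, $v'_i=b$. We allow $v=v'$. A *frame* lists one witnessing pair for each fork, so it contains $O(n)$ tuples. A *congruence* is an equivalence relation on $R$ that is invariant as a subset of $X^{2n}$. Its classes are invariant, since $\mu(x,x,x)=x$.

**Lemma 11.** *Given a frame of an invariant relation $R$, membership in $R$ can be tested in polynomial time.*

*Suppose also that $\sim$ is a congruence on $R$ with $O(1)$ classes, and that $R'\subseteq R$ is an invariant union of classes. With oracles for $\sim$ and for membership in $R'$, one can compute representatives of all classes and a frame of $R'$ in polynomial time.*

*Proof.* Suppose $v,v'$ witness $(i,a,b)$ and $u_i=a$. Then $\mu(u,v,v')$ agrees with $u$ before coordinate $i$ and has $b$ in coordinate $i$. We use this four times.

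(i) Starting from a tuple in the frame, correct its coordinates one at a time to match a target. This succeeds exactly when the target lies in $R$. In particular, the frame generates $R$ under $\mu$.

(ii) Keep one tuple from each class met by the frame. Apply $\mu$ to triples of kept tuples until no new class appears. The union of the classes found is invariant and contains the frame, so it is $R$. This also works for the congruence of agreeing on one or two specified coordinates, and for its intersection with $\sim$.

(iii) We can compute a frame for the tuples of $R$ with a given prefix. Suppose the first $j-1$ coordinates are already constant, and we wish to fix coordinate $j$ to $c$. For $i>j$, a fork $(i,a,b)$ survives exactly when some $u\in R$ has $u_j=c$ and $u_i=a$. Find $u$ by (ii), and use the witnesses $u$ and $\mu(u,v,v')$. Any remaining tuple witnesses the forks with $i\le j$.

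(iv) For each $i,a$, use (ii) to find $u\in R'$ with $u_i=a$, if there is one. Since $R'$ is invariant, $(i,a,b)$ is a fork of $R'$ exactly when some tuple of $R'$ begins with $u_1,\ldots,u_{i-1},b$. Fix this prefix by (iii), and test the class representatives supplied by (ii). ∎

### 6.2 Removing a classical label

**Lemma 12.** *Let $A\in\mathcal S$, and let $Z\subseteq\mathrm{End}(A)$ be a definable commutative $*$-algebra with minimal projections $z_x$, $x\in X$. Then $\mathrm{Eval}(\mathcal S,r,\mathbb K)$ reduces in polynomial time to an evaluation problem in which $A$ is replaced by the sorts $\operatorname{im}z_x$.*

*Proof.* Suppose the network has $n\geq1$ edges of sort $A$. For $x\in X^n$, apply $z_{x_i}$ at both ends of the $i$-th such edge, and call the resulting value $g(x)$. We need $\sum_xg(x)$.

The oracle evaluates any closed network made of these projected tensors and their conjugates. If the two projections on some $A$-edge differ, the value is zero. Otherwise, write each as $\iota_x\iota_x^*$ using O3, and absorb the isometries into the vertices. In particular, we can evaluate $g$.

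*A frame for $\{x:g(x)\ne0\}$.* Build the network in steps, each adding a vertex or joining two legs. Let $\psi_t(x)$ be the gadget after $t$ steps, with $\psi_0=1$. Put $R_t=\{x:\psi_t(x)\ne0\}$.

By Lemma 4(2), the function $x\mapsto\|\psi_t(x)\|^2$ belongs to $\mathcal W$. So $R_t$ is invariant, and the oracle tests membership in it. We have a frame of $R_0=X^n$. We pass from $R_t$ to $R_{t+1}\subseteq R_t$ by Lemma 11.

When a vertex is added, use the congruence of agreeing on the at most $r$ coordinates it involves.

When two legs are joined, let $\rho(x)$ be the reduced operator of $\psi_t(x)$ on these legs. Put
$$x\sim y\iff\operatorname{tr}(\rho(x)\rho(y))\ne0.$$
By Lemma 7, this is a congruence on $R_t$, and $\rho(x)$ is constant up to a positive scalar on each class. Different classes have orthogonal images, so there are boundedly many classes. The oracle decides $\sim$. Finally, $\|\psi_{t+1}(x)\|^2$ is a linear function of $\rho(x)$, so $R_{t+1}$ is a union of classes.

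*Summation.* Let $g_j$ be $g$ summed over its last $n-j$ arguments. Suppose we have an evaluator for $g_j$ and a frame for its nonzero set, with $j\geq 2$. Deleting the last coordinate gives a frame for the set $R$ of $x\in X^{j-1}$ whose row $g_j(x,\cdot)$ is nonzero.

By Lemma 7, these rows are pairwise proportional or orthogonal. Having nonzero inner product is a congruence on $R$ with at most $|X|$ classes. The nonzero set of $g_{j-1}$ is an invariant union of classes. Use Lemma 11 to compute a frame for this set and for each class.

For each class $C$, take a representative $y$ and an element $a_C$ with $g_j(y,a_C)\ne0$. Store $\kappa_C=\sum_ag_j(y,a)/g_j(y,a_C)$. Then
$$g_{j-1}(x)=\kappa_C\,g_j(x,a_C)\qquad(x\in C),$$
and $g_{j-1}$ vanishes outside $R$.

The stored frames identify the class of $x$ without evaluating $g_j$. So one evaluation of $g_{j-1}$ costs at most one evaluation of $g_j$, plus polynomial time. Each value of $g_j$ is a sum of at most exponentially many products of polynomially many input entries and fixed constants, so it has polynomial bit length. We thus reach $g_1$ in polynomial time, and sum it directly. ∎

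### 6.3 Induction on dimension

**Proposition 13.** *Every problem $\mathrm{Eval}(\mathcal S,r,\mathbb K)$ is solvable in polynomial time.*

*Proof.* Let $d$ be the largest dimension of a non-discrete sort in $\mathcal S$, or $0$ if there is none. Call the non-discrete sorts of dimension $d$ *top*. We use lexicographic induction on $d$ and the number of top sorts, for all $r$ and $\mathbb K$ at once. We may assume that no vertex tensor is zero.

**Case 1: all sorts are discrete.** Give each vertex a charge in $\mathbb Z^{\mathcal S}$, recording for each $A$ its number of $A$-legs minus its number of $A^*$-legs. The charges come from a finite set and sum to zero. By Dickson's lemma, there are finitely many minimal nonempty zero-sum multisets of charges. We can therefore greedily partition the vertices into zero-sum groups of bounded size. Replace each group by its tensor product.

At each vertex, pair every $A$-leg with an $A^*$-leg. Regard the pair as one leg of a sort $E_A\cong\mathrm{End}(A)$, supplied by O3. The old edges arrange these pairs in cycles, each computing $\operatorname{tr}(a_1\cdots a_\ell)$. Replace each cycle by a chain of multiplication tensors followed by a trace.

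All edges now have sorts $E_A$. Each $E_A$ has a definable diagonal algebra. Apply Lemma 12 once for each of these sorts. This leaves networks with one-dimensional edges, whose values are products of numbers.

**Case 2: some top sort $A$ is not primitive.** Take a definable $*$-algebra $N\subseteq\mathrm{End}(A)$ other than $\mathbb C1$ and $\mathrm{End}(A)$. If its center is nontrivial, apply Lemma 12 to the center.

Otherwise, O4 gives a unitary $u:B\otimes C\to A$ with $\dim B,\dim C<d$. Insert $uu^*$ on each $A$-edge and absorb its two factors into the end vertices. In both cases $A$ is replaced by sorts of smaller dimension, and induction applies.

**Case 3: top sorts exist and all are primitive.** Call a vertex a *wire* if it is an invertible matrix on two top legs. Suppose another vertex has full rank on a top leg. By Proposition 10 and the maximality of $d$, it has a wire as a tensor factor. Linear algebra finds the factorization, and both factors lie in $\mathcal W$ by O6. Split off wires until every other vertex has deficient rank on each of its top legs.

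The top edges now form cycles and paths through wires. Replace each cycle by the trace of its matrix product. Each remaining path, possibly a single edge, ends at two legs of deficient rank. We compress these paths using a fixed finite set of smaller sorts.

Let $A$ be a top sort or its dual. The projections onto its proper nonzero definable subspaces form a totally bounded set. Fix finitely many of these subspaces $S$ such that every such subspace $U$ satisfies $\|P_U-P_S\|<1$, in operator norm, for one of them. Make each $S$ a sort, with isometry $\iota:S\to A$. This list does not depend on the input.

For each path, choose one end. Let $U$ be the support of the end vertex on that leg. Search the list for an $S$ with $\dim S=\dim U$ and $\iota^*P_U\iota$ invertible. One exists by construction. Then
$$J=P_U\iota\,(\iota^*P_U\iota)^{-1}\in\mathcal W,$$
and $J\iota^*$ is the identity on $U$. Inserting $J\iota^*$ at the chosen end therefore preserves the value. Absorb $\iota^*$ into that vertex. Absorb $J$ and the product of the wires into the vertex at the other end.

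Do this for all paths simultaneously, computing every $U$ before making changes. Each vertex absorbs at most $r$ matrices of polynomial bit length. All top edges have been replaced by edges of smaller dimension, and induction applies. ∎

## 7. Proof of Theorem 1

Lemma 2(4) shows that (a) implies (b).

**Tractability.** Assume (b), and let $\mathcal W$ be the closure of $\mathcal L_0$ under O1–O6. By Lemma 3, all its tensors satisfy $(\star)$. By Lemma 6, it has no obstruction. Proposition 9 gives (a), and Proposition 13 gives a polynomial-time algorithm for $\mathrm{Holant}(\mathcal F)$.

**Hardness.** Assume that (a) fails, and let $\mathcal W$ be the closure of $\mathcal L_0$ under O1–O5. By Proposition 9, it has an obstruction. By Proposition 5, some language in it is #P-hard. By Lemma 3, so is $\mathrm{Holant}(\mathcal F)$.

**Equivalence of (b) and (c).** Since
$$\|\Theta-\Theta^*\|^2=2\operatorname{tr}(\Theta\Theta^*)-2\operatorname{Re}\operatorname{tr}(\Theta^2),$$
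property $(\star)$ is equivalent to $\operatorname{tr}(\Theta^2)=\operatorname{tr}(\Theta\Theta^*)$. Each side contracts eight copies of $\psi$ with eight copies of $\bar\psi$.

Number the eight reduced operators in $\Theta^2$ from left to right. The legs in $A,B,C$ are then joined according to the permutations $(2367),(1256),(3478)$, respectively. In $\Theta\Theta^*$, the same operators occur in the order $1,2,3,4,8,7,6,5$. This gives the permutations $(2376),(1265),(3487)$.

Each side is therefore the value of a closed network on the domain $[q]^{16}$. It is obtained from the gadget by replacing each $f$ by $\hat f$ and closing each leg with the $v_\sigma$ of its part. Every closed network over the $\hat f$ and three unary symbols arises in this way. So (b) says exactly that the two lists
$$\big((\hat f)_{f\in\mathcal F},\,v_{(2367)},v_{(1256)},v_{(3478)}\big),\qquad\big((\hat f)_{f\in\mathcal F},\,v_{(2376)},v_{(1265)},v_{(3487)}\big)$$
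agree on all closed networks.

The family $(\hat f)$ is conjugation-closed. By multilinearity, we may replace its members by their real and imaginary parts. By [Y], agreement is then equivalent to (c).

**Decidability.** Condition (c) asks whether a finite system of polynomial equations with real algebraic coefficients has a real solution. Tarski's procedure decides this. ∎
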